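\documentclass[11pt]{article}
\usepackage[text={15cm,22cm}]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\ind}{index}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\pr}{pr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
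\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\kg}{\mathfrak{g}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{An $L^2$ fixed point theorem on hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a fixed point theorem for the $L^2$-kernel of the undeformed Hodge--Dirac operator on a complete hyperk\"ahler manifold. This operator is usually not Fredholm. Suppose a torus acts by bounded tri-Hamiltonian vector fields. Under pointwise conditions, which involve no model for the geometry at infinity, we show that the dimension of the space of $L^2$ harmonic forms is the number of fixed points. As an application, we determine the $L^2$ harmonic forms on all Cherkis bow varieties of affine type $A$ with generic parameters. These are the smooth versions of the moduli spaces of $\U(r)$-instantons on the $k$-centre Taub--NUT space. The generating function is the character of the Fock space of $rk$ chiral fermions, as predicted in physics by Dijkgraaf--Hollands--Su{\l}kowski--Vafa and Witten. We also treat toric hyperk\"ahler manifolds of Taub--NUT type, and prove that Gibbons' harmonic form on the Lee--Weinberg--Yi monopole space is unique.
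\end{abstract}

\tableofcontents

\section{Introduction}

On a compact manifold, the Atiyah--Segal--Singer theorem \cite{AS,AS3} computes the supertrace of an isometry $g$ on the kernel of an elliptic operator from the fixed points of $g$. Hochs and Wang \cite{HW} showed that the fixed point expression is still an index, the \emph{$g$-index}, if only the fixed point set is compact. They then asked how this index is related to the kernel of the operator. In most of their examples it is the character of the kernel of a \emph{deformed} operator, such as Braverman's \cite{Braverman}. For an undeformed operator with compact resolvent, they found an additional contribution from infinity \cite[Subsection 6.6]{HW}.

The operators of greatest geometric interest are often undeformed and not Fredholm. The main example is $d+d^*$ on a hyperk\"ahler moduli space from gauge theory. Its $L^2$-kernel is the subject of a series of predictions from physics \cite{Sen,VW,DHSV,Witten09}. Our goal is a fixed point theorem for this kernel.

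\subsection*{The main result and some applications}

Let $M$ be a complete hyperk\"ahler manifold, and let $\cH(M)$ be its space of $L^2$ harmonic forms. Let $X$ be a tri-Hamiltonian vector field with finitely many zeros. Suppose that $X$ and $\nabla X$ are bounded, and that $|X|$ is bounded away from zero outside a compact set. The main result, Theorem \ref{thm main}, states that
\[
\dim \cH(M)\geq \#\{\text{zeros of }X\},
\]
with equality if the metric has a potential satisfying a gradient bound. In that case the $g$-index of $d+d^*$ is the character of its $L^2$-kernel, and there is no contribution from infinity. Moreover, $\cH(M)$ is the norm limit of the kernels of the deformed operators as the deformation is switched off.

The hypotheses can be checked directly on hyperk\"ahler quotients. We obtain the following applications.
\begin{itemize}
\item Let $M_v$ be the bow varieties \cite{Cherkis} describing $\U(r)$-instantons on the $k$-centre Taub--NUT space, with generic parameters, where $v$ runs over all topological types. Then
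\[
\sum_v \dim\cH(M_v)\,\mathbf q^v=\prod_{\lambda=1}^r\prod_{j=1}^k\prod_{i\geq0}(1+z_{\lambda j}q^{i})(1+z_{\lambda j}^{-1}q^{i+1}),
\]
in the notation of Theorem \ref{thm bow}. This is the character of an infinite-dimensional representation, the Fock space of $rk$ chiral fermions. It is the answer predicted by the physical arguments in \cite{DHSV,Witten09}.
\item For bows of finite type, which describe monopoles with Dirac singularities, $\dim\cH(M_v)$ is a weight multiplicity in a tensor product of fundamental representations (Example \ref{ex finite}).
\item For a toric hyperk\"ahler manifold of Taub--NUT type, $\dim \cH(M)$ is the number of vertices of the defining arrangement (Corollary \ref{cor toric}). In particular, the harmonic form found by Gibbons \cite{Gibbons} on the Lee--Weinberg--Yi space \cite{LWY} is unique up to scale.
\end{itemize}
We use the hyperk\"ahler quotient metrics throughout. The singular moduli spaces at non-generic parameters, and other gauge groups, are not treated.

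Hitchin \cite{Hitchin} showed that on many hyperk\"ahler quotients, $L^2$ harmonic forms occur only in the middle degree. Counting them is harder. It was done for gravitational instantons by Hausel--Hunsicker--Mazzeo \cite{HHM}, for Hilbert schemes of points in $\C^2$ by Kottke--Rochon \cite{KR}, and for a class of quiver varieties by Dimakis--Rochon \cite{DR}. For $\mathrm{SU}(2)$-monopoles, see \cite{FKS,KR}. These works start from an asymptotic description of the metric, on a compactification with boundary or corners. Our argument needs no such description. Indices of the \emph{deformed} operators on monopole spaces were computed by Stern and Yi \cite{SY}.

\subsection*{Idea of the proof}

The Witten deformation of $d+d^*$ by $t$ times a component of the moment map is Fredholm for all $t>0$. Its kernel has one basis vector for every fixed point. Two things can go wrong as $t\downarrow0$. Vectors in the kernel may escape to infinity, and new harmonic forms may appear.

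On a hyperk\"ahler manifold there are eight Dirac operators with the same square, and the Witten deformation extends to a family parametrised by $\R^8$. This is the supersymmetry algebra of \cite{AF}. Let $\psi$ be a frame of the bundle of kernels, and $H$ the deformed Laplacian. We show that $\la\partial\psi,H^{-1}\partial\psi\ra$ is a \emph{harmonic function} of the parameters. This is an operator version of the non-renormalisation theorem found in physics by Diaconescu and Entin \cite{DE}. By symmetry, the function is of the form $a+bt^{-3}$. If $X$ is bounded, it follows that $\|\partial_t\psi\|=O(t^{-3/4})$. This is integrable, so nothing escapes.

New harmonic forms are excluded by a Hardy inequality for forms of odd degree that is uniform in $t$. It is a quaternionic analogue of estimates by Donnelly--Fefferman \cite{DF} and McNeal \cite{McNeal}.

\subsection*{Outline}

The main result is stated in Section \ref{sec result}. The family of operators is constructed in Section \ref{sec family}, and the harmonic function is studied in Section \ref{sec harm}. The proof is completed in Section \ref{sec proof}. Section \ref{sec ex} contains the applications.

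\subsection*{Notation}

Differential forms are complex-valued, and Hermitian inner products are antilinear in the first entry. The metric is used to identify vectors and covectors. Exterior and interior multiplication are denoted by $\varepsilon$ and $\iota$. We write $I_1,I_2,I_3$ for the imaginary units in $\HH$, and $I_0=1$. The letter $C$ denotes a constant that may change from line to line.

\section{The fixed point formula}\label{sec result}

Throughout, $M$ is a connected, complete hyperk\"ahler manifold of dimension $4n$. So $TM$ is a bundle of left $\HH$-modules. We write $D=d+d^*$ and $\cH(M)=\ker_{L^2}D$.

\subsection{Vector fields and potentials}

Let $\bT$ be a compact torus acting on $M$, preserving the hyperk\"ahler structure. Let $X$ be the vector field generating a dense one-parameter subgroup. We assume that $X$ is \emph{tri-Hamiltonian}: there are functions $\mu_a$ with
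\[
d\mu_a=I_aX,\qquad a=1,2,3.
\]
These functions are $\bT$-invariant. The endomorphism $\nabla X$ is skew and commutes with $\HH$.

\begin{definition}
The vector field $X$ is \emph{admissible} if it has finitely many zeros, $|X|$ and $|\nabla X|$ are bounded, and $|X|$ has a positive lower bound outside a compact set.
\end{definition}

The \emph{quaternionic Hessian} of a function $f$ is the symmetric endomorphism
\[
\Hess_{\HH}f:=\frac14\sum_{a=0}^3I_a(\Hess f)I_a^{-1}.
\]

\begin{definition}
A \emph{subcritical potential} is a smooth, $\bT$-invariant function $F>0$ such that, for a constant $\kappa<1$,
\[
\Hess_{\HH}F=1,\qquad |dF|^2\leq4\kappa F.
\]
\end{definition}

The first condition says that $F$ is an HKT potential in the sense of \cite{GP}. On $\R^3\times S^1$, the function $1+\frac23|x|^2$ is a subcritical potential, with $\kappa=\frac23$.

\subsection{Fixed points}

For $t\geq0$, put $d_t=d+t\,\varepsilon(d\mu_1)$ and $D_t=d_t+d_t^*$. For $t>0$, let $P_t$ be the orthogonal projection onto $\ker_{L^2}D_t$.

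\begin{theorem}[$L^2$ fixed point formula]\label{thm main}
Suppose that $X$ is admissible, and has $N$ zeros.
\begin{enumerate}
\item[(a)] There is an orthogonal projection $P_0$ of rank $N$ such that $\|P_t-P_0\|=O(t^{1/4})$ as $t\downarrow0$. Its image consists of $L^2$ harmonic forms of degree $2n$.
\item[(b)] If $M$ has a subcritical potential, then the image of $P_0$ is all of $\cH(M)$. So $\cH(M)$ is concentrated in degree $2n$, and
\[
\dim\cH(M)=N.
\]
\end{enumerate}
\end{theorem}

If $g\in\bT$ has dense powers, then $\ind_g(D)=\chi(M^g)=N$ by \cite[Subsection 6.9]{HW}. The torus acts trivially on $\cH(M)$ by Lemma \ref{lem inv} below. So part (b) gives
\[
\Tr(g\text{ on }\ker_{L^2}D^+)-\Tr(g\text{ on }\ker_{L^2}D^-)=\ind_g(D).
\]

\begin{remark}
Boundedness of $X$ cannot be dropped: a linear circle action on $\R^4$ has one fixed point, and $\cH(\R^4)=0$. Nor is part (a) true for K\"ahler manifolds, as the rotation of a plane with a cylindrical end shows.
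\end{remark}

In Sections \ref{sec family}--\ref{sec proof}, we assume that $X$ is admissible.

\section{A family of Dirac operators}\label{sec family}

We first recall the Dirac operators on a hyperk\"ahler manifold, in a form that exhibits Verbitsky's $\Sp(2)$-symmetry \cite{Verbitsky}. We deform them in Subsection \ref{sec deform}, and find the kernels of the deformed operators in Subsection \ref{sec kernels}.

\subsection{Eight Dirac operators}

The bundle $\bigwedge T^*M\otimes\C$ is an irreducible Clifford module for $TM\oplus TM$, via
\[
c(\alpha,\beta)=\varepsilon(\alpha)+\iota(\alpha)+i\bigl(\varepsilon(\beta)-\iota(\beta)\bigr).
\]
The operators $c(v)$ are odd and Hermitian, and $c(v)^2=|v|^2$. For an endomorphism $B$ of $TM\oplus TM$, put $c(B)=\sum_jc(v_j)c(Bv_j)$, where $\{v_j\}$ is an orthonormal basis. This depends only on the trace and the skew part of $B$.

We view $e=(e_1,e_2)\in\HH^2$ as a column vector, with conjugate transpose $e^*$. It defines a map $TM\to TM\oplus TM$ by $e\alpha=(e_1\alpha,e_2\alpha)$. In terms of a local orthonormal frame $\{\theta_j\}$, set
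\[
Q(e):=-i\sum_jc(e\theta_j)\nabla_{\theta_j}.
\]
This is a symmetric operator, real linear in $e$. For $e_0=(0,1)$ we have $Q(e_0)=D$.

The group $\Sp(2)$ acts orthogonally on $TM\oplus TM$ by matrix multiplication. Since it is simply connected, this action lifts to parallel, even, unitary automorphisms $U(u)$ of $\bigwedge T^*M\otimes\C$, with $U(u)c(v)U(u)^{-1}=c(uv)$. Hence $U(u)Q(e)U(u)^{-1}=Q(ue)$. Parallel endomorphisms commute with the Hodge Laplacian, and $\Sp(2)$ is transitive on the unit sphere in $\HH^2$. So
\begin{equation}\label{eq Q2}
Q(e)^2=|e|^2D^2.
\end{equation}
For a real one-form $\alpha$ and $e,e'\in\HH^2$, the Clifford relations give
\begin{equation}\label{eq anti}
\{Q(e),c(e'\alpha)\}=-i\,c\bigl(e'(\nabla\alpha)e^*\bigr)-2i\nabla_{(e^*e')\alpha}.
\end{equation}

\subsection{Deformations}\label{sec deform}

Let $\R^5$ be the space of traceless Hermitian $2\times2$ matrices $m$ over $\HH$, normed so that $m^2=|m|^2$. The group $\Sp(2)$ acts on it by conjugation, transitively on spheres. Let $V=\R^5\oplus\operatorname{Im}\HH$. For $y=(m,x)\in V$ and $e\in\HH^2$, put
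\[
\gamma_ye:=me+ex.
\]
Since $e^*me$ is real, we have
\begin{equation}\label{eq norm}
|\gamma_ye|=|y|\,|e|.
\end{equation}
For $a\in\HH^2$, let $\chi(a):=c(aX)$. This is a bounded operator, of norm $|a|\sup|X|$. We define
\[
Q_y(e):=Q(e)+\chi(\gamma_ye).
\]
Writing $x\cdot\mu=\sum_ax_a\mu_a$, we have the symmetries
\begin{equation}\label{eq sym}
Q_{(m,x)}(e)=e^{-ix\cdot\mu}Q_{(m,0)}(e)e^{ix\cdot\mu},\qquad U(u)Q_{(m,x)}(e)U(u)^{-1}=Q_{(umu^*,x)}(ue).
\end{equation}

\begin{proposition}\label{prop susy}
There are operators $H_y$ such that $Q_y(e)^2=|e|^2H_y$ on $\bT$-invariant forms, for all $e\in\HH^2$.
\end{proposition}
\begin{proof}
By \eqref{eq sym} we may take $y=(m,0)$. Let $A=\nabla X$, and apply \eqref{eq anti} with $e'=me$ and $\alpha=X$. Since $A$ is skew and commutes with $\HH$, the endomorphism $mee^*A$ is traceless, and its skew part is
\[
\tfrac12(mee^*+ee^*m)A=\tfrac12\bigl(|e|^2m+e^*me\bigr)A.
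\]
(It is enough to check this identity for diagonal $m$.) Also, $\frac14c(A)=\sum_j\varepsilon(\theta_j)\iota(A\theta_j)$, so that $\nabla_X+\frac14c(A)$ is the Lie derivative $\mathcal L_X$. With \eqref{eq Q2}, we find that
\[
Q_y(e)^2=|e|^2\Bigl(D^2+|m|^2|X|^2-\frac i2c(mA)\Bigr)-2i(e^*me)\mathcal L_X.\qedhere
\]
\end{proof}

Let $\cK$ be the Hilbert space of $\bT$-invariant $L^2$ forms. For $e\neq0$, the operator $Q_y(e)$ is essentially self-adjoint on the compactly supported smooth forms in $\cK$, because $M$ is complete \cite{Chernoff}. By Proposition \ref{prop susy} and boundedness of $\chi$, all of these operators have the same domain $\cK^1$. For fixed $y$ they define the same quadratic form, up to the factor $|e|^2$. So Proposition \ref{prop susy} is an equality of self-adjoint operators on $\cK$, and every $Q_y(e)$ commutes with the bounded functions of $H_y$.

\subsection{Kernels}\label{sec kernels}

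\begin{lemma}\label{lem inv}
For all $t\geq0$, we have $\ker_{L^2}D_t\subset\cK$.
\end{lemma}
\begin{proof}
We follow \cite{Hitchin}. By completeness, a form $\alpha\in\ker_{L^2}D_t$ is annihilated by $d_t$ and $d_t^*$. Let $\varphi_s$ be the flow of $X$. Since $\mathcal L_X=\{d_t,\iota(X)\}$, we have $\varphi_s^*\alpha-\alpha=d_t\beta$, where $\beta=\int_0^s\iota(X)\varphi_{s'}^*\alpha\,ds'$ is square-integrable. This difference lies in the kernel and is orthogonal to it, so it is zero.
\end{proof}

Let $\Omega=\{(m,x)\in V;\ m\neq0\}$.

\begin{proposition}\label{prop kernel}
For $y\in\Omega$, the operator $H_y$ on $\cK$ is Fredholm. Its kernel is $N$-dimensional and consists of even forms. For $t>0$, the space $\ker_{L^2}D_t$ is $N$-dimensional and concentrated in degree $2n$.
\end{proposition}
\begin{proof}
For $q\in\HH$, let $m(q)=\left(\begin{smallmatrix}0&q\\ \bar q&0\end{smallmatrix}\right)$. Then
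\begin{equation}\label{eq frames}
Q_{(m(tI_1),0)}(e_0)=D_t,\qquad Q_{(m(t),0)}(e_0)=\delta_t+\delta_t^*,\quad\text{where }\delta_t=d+t\iota(X).
\end{equation}
By \eqref{eq sym}, the operator $H_y$ depends only on $t=|m|$, up to even unitary equivalence.

At a zero of $X$, the map $\nabla X$ is invertible, since the zero is isolated. The Hessian $I_1\nabla X$ of $\mu_1$ anticommutes with $I_2$. So $\mu_1$ is a Morse function with $N$ critical points, all of index $2n$. Away from any neighbourhood of these points, $D_t^2\geq C^{-1}t^2-Ct$. Therefore Witten's localisation argument \cite{Witten82}, \cite[Chapter 11]{CFKS} applies as on a compact manifold. For large $t$, it shows that the spectral subspace of $D_t^2$ for an interval $[0,C^{-1}t]$ is $N$-dimensional and lies in degree $2n$. The odd operator $D_t$ preserves this subspace, so it vanishes there. With Lemma \ref{lem inv}, this proves the claims for large $t$.

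On $\cK$ we have $\delta_t^2=0$, and
\[
\delta_t=t^{1/2}\,t^{-\deg/2}\,\delta_1\,t^{\deg/2}.
\]
So the $\Z_2$-graded Hilbert complexes $(\cK,\delta_t)$ are isomorphic for all $t>0$. The Fredholm property of $\delta_t+\delta_t^*$, and the dimensions of its even and odd kernels, are therefore independent of $t$. It follows that $P_t$ is continuous in $t>0$. It commutes with the degree operator, so its image stays in degree $2n$.
\end{proof}

\section{A harmonic function}\label{sec harm}

For $y\in\Omega$, let $P_y$ be the projection onto $\ker H_y$. Let $G_y$ be the operator that is zero on this kernel, and inverse to $H_y$ on its orthogonal complement. The operators $Q_y(e_0)$ form an affine family of bounded perturbations of $D$, and are Fredholm with kernels of constant dimension. So $P_y$ and $G_y$ depend smoothly on $y$, as bounded operators from $\cK$ to $\cK^1$. We often omit the subscript $y$.

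\begin{theorem}\label{thm harm}
The squared Hilbert--Schmidt norm
\[
h(y):=\|G_y\chi(a)P_y\|_{HS}^2
\]
is independent of the unit vector $a\in\HH^2$, and $h$ is a harmonic function on $\Omega$.
\end{theorem}

The proof takes up the rest of this section. It uses only \eqref{eq norm}, Proposition \ref{prop susy}, and the absence of odd forms in the kernel.

\subsection{Triality}

We write $E$ and $E'$ for the domain and the target of the maps $\gamma_z$, $z\in V$. For $e\in E$, define $\rho_e\colon V\to E'$ by $\rho_ez=\gamma_ze$. All three spaces have real dimension eight. Polarising \eqref{eq norm} gives
\begin{equation}\label{eq cliff}
\gamma_z^T\gamma_w+\gamma_w^T\gamma_z=2\la z,w\ra,\qquad \rho_e^T\rho_{e'}+\rho_{e'}^T\rho_e=2\la e,e'\ra,
\end{equation}
and the same relations with the transposes on the right. So $E\oplus E'$ is the spinor module of $V$, and $V\oplus E'$ is the spinor module of $E$. In particular, the maps $\rho_{e'}^T\rho_e$, for unit vectors $e,e'$, generate $\mathrm{SO}(V)$.

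We extend these maps and inner products complex multilinearly. If $p\in V_\C$ is a nonzero null vector, then \eqref{eq cliff} shows that $\ker\gamma_p=\im\gamma_p^T$. This is a four-dimensional isotropic subspace. The same holds for $\rho_e$, if $e\in E_\C$ is nonzero and null.

\begin{lemma}\label{lem span}
Let $p\in V_\C$ be a nonzero null vector.
\begin{enumerate}
\item[(a)] The vectors $\rho_e^Ta$, for $e\in\ker\gamma_p$ and $a\in E'_\C$, span $p^\perp$.
\item[(b)] The vectors $\gamma_ze$, for $e\in\ker\gamma_p$ and $z\in V_\C$, span $E'_\C$.
\end{enumerate}
\end{lemma}
\begin{proof}
A vector $z$ is orthogonal to the vectors in (a) if and only if $\gamma_z\gamma_p^T=0$. The skew part of this map is the image of $z\wedge p$ under a half-spin representation of $\mathfrak{so}(8,\C)$, which is faithful. So the condition is equivalent to $z\in\C p$.

If $b$ is orthogonal to the vectors in (b), then $\gamma_p\gamma_z^Tb=0$ for all $z$. For $e=\gamma_p^Tb$, this means that $\rho_ez=2\la p,z\ra b$. Since $\rho_e$ has rank at least four if $e\neq0$, we get $e=0$, and hence $b=0$.
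\end{proof}

\subsection{The bundle of kernels}

Let $\psi=\psi_y\colon\C^N\to\cK$ be a smooth local family of isometries onto $\ker H_y$. For two maps $A,B\colon\C^N\to\cK$, we write $(A,B)=\Tr(A^*B)$. For $z\in V$ and $a\in E'$, set
\[
u(z):=G\,\partial_z\psi,\qquad \eta(a):=-G\chi(a)\psi.
\]
These maps take values in the even and the odd forms, respectively. Differentiating $Q(e)\psi=0$ gives
\begin{equation}\label{eq first}
Q(e)\partial_z\psi=-\chi(\gamma_ze)\psi.
\end{equation}
Applying $G$, and then $Q(e)$, we find that
\begin{equation}\label{eq mult}
Q(e)u(z)=\eta(\gamma_ze),\qquad Q(e)\eta(a)=(1-P)\partial_{\rho_e^Ta}\psi.
\end{equation}

\begin{lemma}\label{lem flat}
Locally, $\psi$ can be chosen so that $P\partial_z\psi=0$ for all $z$. For real vectors $w,z,a$, we have
\[
(\partial_w\psi,u(z))=h\,\la w,z\ra,\qquad (\eta(a),\eta(a))=h\,|a|^2,
\]
for a single function $h$.
\end{lemma}
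\begin{proof}
For unit vectors $e,e'\in E$, the operator $Q(e')Q(e)G$ is unitary on $(\ker H)^\perp$ and commutes with $G$. By \eqref{eq mult}, it maps $(1-P)\partial_z\psi$ to $(1-P)\partial_{z'}\psi$, where $z'=\rho_{e'}^T\rho_ez$. So the matrix-valued bilinear forms
\[
(\partial_w\psi)^*(1-P)\partial_z\psi\qquad\text{and}\qquad(\partial_w\psi)^*G\,\partial_z\psi
\]
in $(w,z)$ are $\mathrm{SO}(V)$-invariant. Hence they are multiples of $\la w,z\ra$. The antisymmetric part of the first form is the curvature of the connection $P\partial$ on the bundle of kernels. So this connection is flat, and we can take $\psi$ to be parallel. The trace of the second form defines $h$. Finally, \eqref{eq mult} gives $(\eta(\gamma_ze),\eta(\gamma_ze))=|e|^2(\partial_z\psi,u(z))$.
\end{proof}

This proves the first claim in Theorem \ref{thm harm}. From now on, $\psi$ is parallel.

\subsection{Second derivatives}

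For real arguments, define
\[
S(w,w';z):=(\partial_w\partial_{w'}\psi,u(z)),\qquad R(a,b;w):=(\eta(a),\partial_w\eta(b)).
\]
We extend $S$ and $R$ to complex \emph{trilinear} forms. Polynomial identities that hold for real arguments then hold for complex ones.

\begin{lemma}\label{lem R}
There is a smooth function $\sigma$ with values in $V_\C$ such that
\begin{equation}\label{eq R}
R(a,b;w)=\la a,b\ra\Bigl(\partial_wh-\frac12\la\sigma,w\ra\Bigr)-\frac14\la a,\gamma_\sigma\gamma_w^Tb\ra.
\end{equation}
Its real part is $\frac23\operatorname{grad}h$.
\end{lemma}
\begin{proof}
Let $p\neq0$ be null, and let $e\in\ker\gamma_p$. Differentiating \eqref{eq first} gives $Q(e)\partial_w^2\psi=-2\chi(\gamma_we)\partial_w\psi$. We pair this with $G\eta(a)$, for real arguments, and use \eqref{eq mult}. The result expresses $S(w,w;\rho_e^Ta)$ as a trilinear function of $(\gamma_we,w,a)$. So $S(p,p;\rho_e^Ta)=0$. By Lemma \ref{lem span}(a), the linear form $S(p,p;\cdot)$ is a multiple of $\la p,\cdot\ra$. The factor is holomorphic and homogeneous of degree one in $p$. It is therefore a section of $\mathcal O(1)$ on the quadric, and so is the restriction of a linear form. Thus
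\[
S(p,p;z)=\la\sigma,p\ra\la p,z\ra
\]
on the null cone, for a unique $\sigma\in V_\C$. The tangent space to the cone at $p$ is $p^\perp$. Differentiating, we get
\begin{equation}\label{eq S}
2S(p,l;z)=\la\sigma,p\ra\la l,z\ra+\la\sigma,l\ra\la p,z\ra\qquad\text{for }l\in p^\perp.
\end{equation}

Next, we differentiate the first equality in \eqref{eq mult}, and pair it with $\eta(a)$. For real arguments, and $l=\rho_e^Ta$, Lemma \ref{lem flat} gives
\[
\begin{split}
R(a,\gamma_ze;w)&=(\eta(a),\chi(\gamma_we)u(z))+(\partial_l\psi,\partial_wu(z))\\
&=(\eta(a),\chi(\gamma_we)u(z))+\la l,z\ra\partial_wh-S(w,l;z).
\end{split}
\]
Now substitute $w=p$ and $e\in\ker\gamma_p$, and write $b=\gamma_ze$. The first term vanishes. We have $l\in p^\perp$ and $\la l,z\ra=\la a,b\ra$. Also $\gamma_p^Tb=2\la p,z\ra e$, so that
\[
\la\sigma,l\ra\la p,z\ra=\la a,\gamma_\sigma e\ra\la p,z\ra=\tfrac12\la a,\gamma_\sigma\gamma_p^Tb\ra.
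\]
So \eqref{eq S} yields \eqref{eq R} for these $b$ and $w=p$. The general case follows from Lemma \ref{lem span}(b), and the fact that null vectors span $V_\C$.

For a real unit vector $a$ and real $w$, \eqref{eq R} reads $R(a,a;w)=\partial_wh-\frac34\la\sigma,w\ra$. On the other hand, $2\operatorname{Re}R(a,a;w)=\partial_wh$ by Lemma \ref{lem flat}. This gives the last claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm harm}}

By Lemma \ref{lem R}, it is enough to show that $\operatorname{div}\sigma=0$. Choose a null vector $q\in E_\C$ with $\la q,\bar q\ra=\frac12$. Extending $Q$ complex linearly, we have $\{Q(q),Q(\bar q)\}=H$. Let $W=\ker\rho_q$. Then $\overline W=\ker\rho_{\bar q}$ and $V_\C=W\oplus\overline W$. Choose a basis $p_1,\dots,p_4$ of $W$. Write $\partial_i=\partial_{p_i}$ and $b_i=\gamma_{p_i}\bar q$.

The operator $Q(q)$ commutes with $\partial_i$, because $\gamma_{p_i}q=0$. By \eqref{eq cliff} and \eqref{eq mult}, we have $Q(q)\eta(b_i)=\partial_i\psi$. Hence
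\[
\Lambda_{ij}:=\partial_i\eta(b_j)-\partial_j\eta(b_i)
\]
is annihilated by $Q(q)$. It takes values in the odd forms, on which $H$ is invertible. So $\Lambda_{ij}=Q(q)Q(\bar q)G\Lambda_{ij}$. Define $\Lambda'_{ij}$ in the same way from the vectors $\bar p_i$ and $\bar b_i$. It is annihilated by $Q(\bar q)$, and is therefore orthogonal to the image of $Q(q)$. Since $R(b_j,b_l;p_k)=(\eta(\bar b_j),\partial_k\eta(b_l))$, we conclude that
\begin{equation}\label{eq closed}
\sum_{i,j,k,l}\epsilon^{ijkl}\,\partial_iR(b_j,b_l;p_k)=\frac14\sum_{i,j,k,l}\epsilon^{ijkl}(\Lambda'_{ij},\Lambda_{kl})=0.
\end{equation}

As $\bar q$ is null, we have $\la b_j,b_l\ra=0$. So \eqref{eq R} gives
\[
R(b_j,b_l;p_k)=-\tfrac14\vartheta(p_j,\sigma,p_k,p_l),\qquad\text{where }\vartheta(z_1,z_2,z_3,z_4):=\la\bar q,\gamma_{z_1}^T\gamma_{z_2}\gamma_{z_3}^T\gamma_{z_4}\bar q\ra.
\]
The component of $\sigma$ in $\overline W$ does not contribute. Indeed, it annihilates $\bar q$, and anticommuting it to the right leaves only multiples of $\la b_j,b_k\ra$ and $\la b_j,b_l\ra$. On $W$, the form $\vartheta$ is alternating. It is nonzero there, because the spinor module is $\bigwedge W\cdot\bar q$, and its top degree part is the line $\C q$ annihilated by $W$.

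Write $\sum_i\sigma^ip_i$ for the component of $\sigma$ in $W$. Then \eqref{eq closed} says that $\sum_i\partial_i\sigma^i=0$. Interchanging $q$ and $\bar q$ gives the same equality for $\overline W$. The sum of the two is $\operatorname{div}\sigma=0$. \qed

\section{Proof of the fixed point formula}\label{sec proof}

Part (a) of Theorem \ref{thm main} follows quickly from Theorem \ref{thm harm}. For part (b), we also need the Hardy inequality in Subsection \ref{sec Hardy}.

\subsection{Convergence of the kernels}

\begin{proof}[Proof of Theorem \ref{thm main}(a)]
Multiplication by $e^{ix\cdot\mu}$ commutes with $\chi(a)$, and $U(u)\chi(a)U(u)^{-1}=\chi(ua)$. So by \eqref{eq sym}, the function $h(m,x)$ depends only on $|m|$. By Theorem \ref{thm harm}, it is a radial harmonic function on $\R^5\setminus\{0\}$. Hence
\[
h=h_0+h_1|m|^{-3}
\]
for constants $h_0$ and $h_1$.

Let $\psi_t$ be a parallel frame along the ray $y=(m(tI_1),0)$, $t>0$. By \eqref{eq frames} and Lemma \ref{lem inv}, we have $P_t=\psi_t\psi_t^*$. The derivative $\dot\psi_t$ takes values in $(\ker H)^\perp$. By \eqref{eq first} and Lemma \ref{lem flat}, we have for $t\leq1$
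\[
\|\dot\psi_t\|_{HS}^2\leq\|H^{1/2}\dot\psi_t\|_{HS}\,\|G^{1/2}\dot\psi_t\|_{HS}\leq\sqrt N\,\sup|X|\,\sqrt h\leq Ct^{-3/2}.
\]
So $\psi_t$ converges to an isometry $\psi_0$, and $\|\psi_t-\psi_0\|=O(t^{1/4})$. Its image lies in degree $2n$ by Proposition \ref{prop kernel}. Since $D\psi_t=(D-D_t)\psi_t\to0$ and $D$ is closed, $D\psi_0=0$. Take $P_0=\psi_0\psi_0^*$.
\end{proof}

\subsection{A Hardy inequality}\label{sec Hardy}

Let $F$ be a subcritical potential.

\begin{proposition}\label{prop Hardy}
There is a constant $C$ such that for all $y=(m,0)\in V$, and all odd forms $w\in\cK^1$,
\[
\|F^{-1/2}w\|\leq C\|H_y^{1/2}w\|.
\]
\end{proposition}
\begin{proof}
We may assume that $w$ is smooth and compactly supported. By \eqref{eq sym}, we may also assume that $m$ is diagonal. For $\xi\in\mathfrak{sp}(2)$, and a symmetric endomorphism $B$ of $TM$ commuting with $\HH$, put $N_\xi(B)=-\frac i4c(\xi B)$. The operators $N_\xi(1)$ are the Hermitian generators of the representation $U$.

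Let $f$ be an invariant function, and let $e,e'\in\HH^2$ be unit vectors with $e^*e'=0$. We apply \eqref{eq anti} to the pairs $(eI_a,e'I_a)$, and average over $a=0,\dots,3$. The first order term is zero. The deformation contributes the average of $2\la I_a^{-1}({e'}^*me)I_aX,df\ra$. This is a real multiple of $Xf$, so it vanishes as well. Therefore,
\[
\frac14\sum_{a=0}^3\{Q_y(eI_a),c(e'I_a\,df)\}=2N_\xi(\Hess_\HH f),\qquad\text{for }\xi=e'e^*-e{e'}^*.
\]
These elements $\xi$ form a nonzero adjoint orbit, so they span $\mathfrak{sp}(2)$. Hence for every $\xi\in\mathfrak{sp}(2)$, there is a constant $C_\xi$, independent of $y$, such that
\begin{equation}\label{eq Ward}
|\la w,N_\xi(\Hess_\HH f)w\ra|\leq C_\xi\|H_y^{1/2}w\|\,\bigl\||df|\,w\bigr\|.
\end{equation}

Let $\xi_1=\diag(I_1,0)$ and $\xi_2=\diag(0,I_1)$. If $\Pi$ is the projection onto a quaternionic line in $TM$, then $N_{\xi_j}(\Pi)$ is a sum of two commuting operators with eigenvalues $\pm\frac12$. So its eigenvalues are $0$ and $\pm1$. The operators $N_{\xi_1}(1)$ and $N_{\xi_2}(1)$ therefore have integer eigenvalues. They commute with each other, and with $H_y$ since $m$ is diagonal. So we may assume that $w$ is a joint eigenvector.

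The two eigenvalues cannot both be zero. Indeed, $w$ would then be fixed by $U(-1)$. But for $\xi=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ one has $N_\xi(1)=\deg-2n$ and $\exp(\pi\xi)=-1$, so $U(-1)=(-1)^{\deg}$. Choose $j$ such that $N_{\xi_j}(1)w=\nu w$ with $|\nu|\geq1$.

Take $f=\log F$, and let $\Pi$ be the projection onto $\HH\,dF$. Then
\[
\Hess_\HH f=\frac1F\Bigl(1-\frac{|dF|^2}{4F}\,\Pi\Bigr),\qquad |df|\leq2F^{-1/2}.
\]
So for $\xi=\xi_j$, the left hand side of \eqref{eq Ward} is at least $(1-\kappa)\|F^{-1/2}w\|^2$. The claim follows.
\end{proof}

\subsection{No other harmonic forms}

\begin{proof}[Proof of Theorem \ref{thm main}(b)]
By Lemma \ref{lem inv}, and Proposition \ref{prop Hardy} with $y=0$, every element of $\cH(M)$ is invariant and even. Let $\alpha\in\cH(M)$, and suppose that $P_0\alpha=0$. We show that $\alpha=0$.

For $t>0$, the operator $D_t$ is Fredholm on $\cK$. So there is an odd form $w_t\in\cK^1$ with $D_tw_t=\alpha-P_t\alpha$. By Proposition \ref{prop Hardy}, we have $\|F^{-1/2}w_t\|\leq C\|\alpha\|$, with $C$ independent of $t$.

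Let $\varphi_R\colon M\to[0,1]$ be equal to one on the ball $B_R$ of radius $R$ about a base point, supported in $B_{2R}$, and such that $|d\varphi_R|\leq C/R$. Then
\[
|\la\alpha-P_t\alpha,\varphi_R\alpha\ra|=|\la w_t,D_t(\varphi_R\alpha)\ra|\leq C\|\alpha\|\Bigl(\bigl\|F^{1/2}|d\varphi_R|\,\alpha\bigr\|+t\,\|F^{1/2}\varphi_R\alpha\|\Bigr).
\]
The function $F^{1/2}$ is Lipschitz, so $F^{1/2}|d\varphi_R|$ is bounded uniformly in $R\geq1$. Letting $t\downarrow0$ and using part (a), we obtain
\[
\la\alpha,\varphi_R\alpha\ra\leq C\|\alpha\|\,\|\alpha\|_{L^2(M\setminus B_R)}.
\]
Now let $R\to\infty$.
\end{proof}

\section{Examples and applications}\label{sec ex}

We explain in Subsection \ref{sec quot} how to check the hypotheses of Theorem \ref{thm main} on a hyperk\"ahler quotient. Toric manifolds are treated in Subsection \ref{sec toric}. The result on instantons is stated in Subsection \ref{sec bow}, and proved in Subsections \ref{sec bow X} and \ref{sec bow F}.

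\subsection{Quotients of flat spaces}\label{sec quot}

Let $\cA$ be a flat hyperk\"ahler manifold, possibly an affine Hilbert space. Let a group $\cG$, with Lie algebra $\kg$, act on it preserving this structure, with moment map $\Phi$. For $u\in\kg$, we write $u^\#$ for the induced vector field, and $u\cdot\tau$ for its derivative in the direction $\tau$. Let $M=\Phi^{-1}(\zeta)/\cG$ be a smooth hyperk\"ahler quotient \cite{HKLR}. At a point $c\in\Phi^{-1}(\zeta)$, the spaces $I_a\kg^\#$, $a=0,\dots,3$, are mutually orthogonal. The tangent space to $M$ is the orthogonal complement of the image of
\[
\cD_c\colon\kg^4\to T_c\cA,\qquad(u_0,\dots,u_3)\mapsto\sum_aI_au_a^\#.
\]
We write $\pr$ for the projection onto this complement.

Let $Y$ be a parallel, $\cG$-invariant vector field on $\cA$ with a $\cG$-invariant moment map. It induces a tri-Hamiltonian vector field
\begin{equation}\label{eq X}
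X=\pr Y=Y-u^\#
\end{equation}
on $M$, where $u=u(c)\in\kg$ minimises $\|Y-u^\#\|$. Both $|X|$ and $\|u^\#\|$ are at most $\|Y\|$.

\begin{lemma}\label{lem quot}
We have $\nabla_\tau X=-\pr(u\cdot\tau)$. If $f$ is a smooth $\cG$-invariant function on $\cA$, then the quaternionic Hessian of the induced function on $M$ is the restriction to $TM$ of the quadratic form $\Hess_\HH f$.
\end{lemma}
\begin{proof}
The first claim follows by differentiating \eqref{eq X} and applying $\pr$. For the second, lift the geodesic with initial velocity $\tau$ horizontally. The lift is a geodesic in $\Phi^{-1}(\zeta)$. Its acceleration $\ddot c$ in $\cA$ is therefore normal to this level set, and is determined by $d\Phi(\ddot c)=-\Hess\Phi(\tau,\tau)$. The components of $\Hess\Phi(\tau,\tau)$ are $\la I_a(u\cdot\tau),\tau\ra$, for $u\in\kg$ and $a=1,2,3$. So $\Hess_\HH\Phi=0$, and the accelerations for $\tau,I_1\tau,I_2\tau,I_3\tau$ add up to zero.
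\end{proof}

\subsection{Toric manifolds}\label{sec toric}

Let $\bT$ be a flat torus of dimension $n$, with Lie algebra $\mathfrak t$. Let $b_1,\dots,b_l\in\mathfrak t$ be lattice vectors. The group $\U(1)^l$ acts on $\cA=\HH^l\times\bT\times(\mathfrak t\otimes\R^3)$, coordinatewise on $\HH^l$ and by translations along the $b_i$ on $\bT$. For $\zeta_i\in\R^3$, the moment map equations for $q\in\HH^l$ and $x\in\mathfrak t\otimes\R^3$ are
\[
\nu(q_i)+\la b_i,x\ra=\zeta_i,
\]
where $\nu\colon\HH\to\R^3$ is the Hopf map. Suppose the action on the solution set is free. The quotient $M$ is a Taub--NUT deformation of a toric hyperk\"ahler manifold as in \cite{BD}. A \emph{vertex} is a point $x$ that is the only common point of some of the flats $\{\la b_i,x\ra=\zeta_i\}$.

\begin{corollary}\label{cor toric}
The space $\cH(M)$ lies in the middle degree, and its dimension is the number of vertices.
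\end{corollary}
\begin{proof}
Let $Y\in\mathfrak t$ generate a dense subgroup of $\bT$. With $u$ as in \eqref{eq X}, we have
\[
|X|^2=\Bigl|Y-\sum_iu_ib_i\Bigr|^2+\sum_iu_i^2|q_i|^2\leq|Y|^2.
\]
Suppose that $|u|\to\infty$ and $u/|u|\to u'$ along a sequence. Then $\sum_iu_i'b_i=0$, and $q_i\to0$ whenever $u_i'\neq0$. The corresponding flats then have a common point. Over this point, $u'$ has a zero on the level set, which contradicts freeness. So $u$ is bounded, and by Lemma \ref{lem quot} so is $\nabla X$.

If $|X|\to0$ and $u\to u'$ along a sequence, then $Y=\sum_iu_i'b_i$, and $q_i\to0$ whenever $u_i'\neq0$. The corresponding $b_i$ span $\mathfrak t$, by the choice of $Y$. So $x$ converges to a vertex, and the sequence is bounded. There is exactly one point of $M$ over each vertex, and it is a zero of $X$. So $X$ is admissible.

By Lemma \ref{lem quot}, the function $F=1+\frac12|q|^2+\frac23|x|^2$ satisfies $\Hess_\HH F=1$. Also $|dF|^2\leq|q|^2+\frac{16}9|x|^2\leq\frac83F$. So Theorem \ref{thm main} applies.
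\end{proof}

\begin{example}
For $n=1$, we recover the result of \cite{HHM} for multi-Taub--NUT spaces. If the $b_i$ form a basis of the lattice, there is a single vertex. This case includes the Lee--Weinberg--Yi metric \cite{LWY} for centred $\mathrm{SU}(n+2)$-monopoles of charge $(1,\dots,1)$. So the harmonic form in \cite{Gibbons} spans $\cH(M)$, as S-duality requires.
\end{example}

\subsection{Instantons on multi-Taub--NUT spaces}\label{sec bow}

We recall Cherkis' bow varieties \cite{Cherkis,NT}. Cut a circle at $k\geq1$ points, called \emph{edges}, into closed intervals $J_1,\dots,J_k$. Mark $r\geq1$ distinct interior points $\lambda$ on these intervals. The edges and marked points divide the circle into \emph{segments} $\beta$. Choose a rank $v_\beta\geq0$ for each segment.

At a marked point $\lambda$ with adjacent ranks $v'\leq v''$, write $\C^{v''}=\C^{v'}\oplus\C^{v''-v'}$. If $v''-v'\geq2$, we say there is a \emph{pole} at $\lambda$, on the side of the larger rank. Let $\varrho_a/(s-\lambda)$, $a=1,2,3$, be the solution of Nahm's equations given by the irreducible representation of $\mathfrak{su}(2)$ on $\C^{v''-v'}$. Let $T^\circ$ be the sum of these model solutions, each cut off to a small neighbourhood of its pole. A point of the affine Hilbert space $\cA$ consists of
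\begin{itemize}
\item a function $T=(T_0,\dots,T_3)\in T^\circ+\bigoplus_\beta L^2(\beta,\mathfrak u(v_\beta)\otimes\HH)$;
\item an element of $T^*\operatorname{Hom}(\C^{v'},\C^{v''})$ for each edge, with adjacent ranks $v',v''$;
\item an element of $T^*\C^{v'}$ for each marked point with $v'=v''$.
\end{itemize}
We write $B$ for the finite-dimensional components together, and $\nabla_s=d/ds+T_0$. The group $\cG$ consists of the $H^1$ maps $g_\beta\colon\beta\to\U(v_\beta)$ whose two values at each marked point satisfy $g''=g'\oplus1$. It acts on $\cA$ by gauge transformations. For $\zeta_1,\dots,\zeta_k\in\R^3$, we use the level $u\mapsto-i\sum_j\zeta_j\tr u(s_j)$, where $s_j$ is the left endpoint of $J_j$. The moment map equations are Nahm's equations $\nabla_sT_1=[T_2,T_3]$ and its cyclic permutations, with the usual matching conditions. We call $\zeta$ \emph{generic} if
\[
\sum_jd_j\zeta_j\neq0\qquad\text{for all nonzero }(d_1,\dots,d_k)\in\Z_{\geq0}^k.
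\]
Then the quotient $M_v$ is a complete hyperk\"ahler manifold, possibly empty. It is a smooth version of a moduli space of $\U(r)$-instantons on the $k$-centre Taub--NUT space.

A \emph{string} is a path in the circle that starts at a marked point, moves in one direction, and ends at an edge. It may go around the circle any number of times. Attach a variable $q_\beta$ to each segment, and write $\mathbf q^v=\prod_\beta q_\beta^{v_\beta}$ and $q=\prod_\beta q_\beta$. Let $z_{\lambda j}$ be the product of the $q_\beta$ along the shortest positively directed string from $\lambda$ to the $j$th edge.

\begin{theorem}\label{thm bow}
Let $\zeta$ be generic. For all $v$, the space $\cH(M_v)$ is finite-dimensional and lies in the middle degree. We have
\begin{equation}\label{eq Fock}
\sum_v\dim\cH(M_v)\,\mathbf q^v=\prod_{\lambda}\prod_{j=1}^k\prod_{i\geq0}(1+z_{\lambda j}q^i)(1+z_{\lambda j}^{-1}q^{i+1}).
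\end{equation}
\end{theorem}

\begin{example}
Let $k=r=1$, and let both ranks equal $n$. Then $M_v$ is the Hilbert scheme of $n$ points on the Taub--NUT space. By Jacobi's triple product formula, $\dim\cH(M_v)$ is the number of partitions of $n$. The same complex manifold with Nakajima's metric has a flat factor $\R^4$, and has no $L^2$ harmonic forms.
\end{example}

\begin{example}\label{ex finite}
Suppose one of the segments has rank zero. Then at most one string from a given marked point to a given edge can contribute to \eqref{eq Fock}. So $\dim\cH(M_v)$ is the number of $r\times k$ matrices with entries $0$ and $1$ whose row and column sums have values determined by $v$. If the column sums are $l_1,\dots,l_k$, this is the dimension of a weight space in the representation $\bigwedge^{l_1}\C^r\otimes\dots\otimes\bigwedge^{l_k}\C^r$ of $\mathrm{GL}(r,\C)$.
\end{example}

Let $\xi$ be a real function that is constant on each segment, and whose integrals over the segments are linearly independent over $\mathbb Q$. Let $Y$ be the translation of $T_0$ by $i\xi$. Translations with integrals in $2\pi\Z$ are gauge transformations. So the induced vector field $X$ generates a torus action on $M_v$.

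We use three known facts.
\begin{enumerate}
\item[(F1)] The operator $\cD_c$ is Fredholm, with index independent of $c\in\cA$. If it is injective, the quaternionic dimension of its cokernel is
\[
\sum_{\text{edges}}v'v''+\frac12\sum_{\text{marked points}}\bigl(v'(v'+1)+v''(v''+1)\bigr)-\sum_\beta v_\beta^2.
\]
This is the dimension formula for bow varieties \cite{Cherkis,NT}. It also holds for bows on a line.
\item[(F2)] Near a pole, in the gauge $T_0=0$, a solution is the sum of $\varrho_a/(s-\lambda)$ and a convergent power series in $|s-\lambda|^{1/2}$, which depends smoothly on the solution \cite{Hurtubise,Bielawski}.
\item[(F3)] The fixed points of the torus correspond bijectively to the finite sets of strings that together cover each segment $\beta$ exactly $v_\beta$ times. This follows from Takayama's identification of $M_v$ with an algebraic bow variety \cite{Takayama,NT}, and Nakajima's parametrisation of its fixed points by Maya diagrams \cite{Nakajima}.
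\end{enumerate}
It is enough to know (F3) for one generic $\zeta$; see Remark \ref{rem zeta}. By (F3), the right hand side of \eqref{eq Fock} is the generating function of the numbers of zeros of $X$. So Theorem \ref{thm bow} follows from Theorem \ref{thm main}, applied to each component of $M_v$, and Propositions \ref{prop adm} and \ref{prop pot} below.

\subsection{The vector field on a bow variety}\label{sec bow X}

\begin{lemma}\label{lem sup}
There is a constant $C$ such that $\sup|u|\leq C\|u^\#\|$, for all $u\in\kg$ and at all points of $\Phi^{-1}(\zeta)$.
\end{lemma}
\begin{proof}
Suppose that $\sup|u|=1$, in the operator norm, and that $\epsilon=\|u^\#\|$ is small. Along each segment, the eigenvalues of $-iu(s)$ vary by at most $C\epsilon$. After replacing $u$ by $-u$ if necessary, we can choose $b\in(\delta,1)$ at distance at least $\delta$ from all eigenvalues, and smaller than one of them. Here $\delta>0$ depends only on $v$. Let $\Pi(s)$ be the spectral projection of $-iu(s)$ for $(b,\infty)$. Then $i\Pi\in\kg$, and $\|(i\Pi)^\#\|\leq C\epsilon$ because of the spectral gap.

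At a marked point, $u$ vanishes on $\C^{v''-v'}$. So $\Pi$ has constant rank $d_j$ on $J_j$. After a gauge transformation, $\Pi$ is the projection onto the first $d_j$ coordinates. Then $(i\Pi)^\#$ and $\la\Phi,i\Pi\ra$ vanish at $T^\circ$. Writing $c=T^\circ+\tau$, we get
\[
\la\Phi_a(c),i\Pi\ra=\tfrac12\la I_a(i\Pi\cdot\tau),\tau\ra,\qquad(i\Pi)^\#=i\Pi\cdot\tau.
\]
The map $\tau\mapsto i\Pi\cdot\tau$ is skew, commutes with $\HH$, and has eigenvalues $0$ and $\pm i$. Therefore $|\sum_jd_j\zeta_j|\leq C\|(i\Pi)^\#\|^2\leq C\epsilon^2$. There are finitely many possibilities for $(d_j)\neq0$. As $\zeta$ is generic, this bounds $\epsilon$ from below.
\end{proof}

\begin{remark}\label{rem zeta}
For fixed $v$, the proof only requires $\zeta$ to avoid finitely many subspaces of codimension three, and the constant is locally uniform in $\zeta$. So paths of such parameters lift to complete paths normal to the level sets. The resulting manifolds $M_v$ are therefore equivariantly diffeomorphic.
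\end{remark}

\begin{lemma}\label{lem nondeg}
There is a $\delta>0$ such that at every point of $M_v$ where $|X|<\delta$, we have $|\nabla_\tau X|\geq\delta|\tau|$ for all tangent vectors $\tau$.
\end{lemma}
\begin{proof}
Consider a sequence of points $c\in\Phi^{-1}(\zeta)$ along which $|X|\to0$. It is enough to bound $\nabla X$ from below along a subsequence. Let $u$ be as in \eqref{eq X}. It is uniformly bounded by Lemma \ref{lem sup}. Let $\Xi$ be a primitive of $\xi$ on each $J_j$. Then
\begin{equation}\label{eq small}
\nabla_s(u+i\Xi)\to0,\qquad[u,T_a]\to0\quad(a=1,2,3),\qquad u\cdot B\to0,
\end{equation}
where the first two limits are in $L^2$. After passing to a subsequence, the eigenvalues of $u$ on each segment converge uniformly to functions $-i(\Xi+\alpha)$, with $\alpha$ constant. Let $\hat u\in\kg$ be obtained from $u$ by replacing each eigenvalue by its limit. Then $\sup|u-\hat u|\to0$. The skew operator $L\colon\tau\mapsto\hat u\cdot\tau$ has finitely many eigenvalues, which do not change along the sequence.

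Let $c^0$ be obtained from $c$ by deleting the off-diagonal blocks of $\nabla_s$ and $T_a$ with respect to the eigenbundles of $\hat u$, and projecting $B$ to $\ker L$. By \eqref{eq small}, we have $\|c-c^0\|\to0$. By Lemma \ref{lem sup}, it follows that
\[
\|(\cD_c-\cD_{c^0})\mathbf u\|\leq o(1)\|\cD_c\mathbf u\|,\qquad\mathbf u\in\kg^4.
\]
So $\cD_{c^0}$ is eventually injective, and the orthogonal projections onto the cokernels of $\cD_c$ and $\cD_{c^0}$ differ by $o(1)$ in norm. The vector field $Y-\hat u^\#$ vanishes at $c^0$. Hence $\cD_{c^0}$ intertwines $\operatorname{ad}\hat u$ with $L$, and $L$ preserves its cokernel. We claim that $L$ has no kernel there. Given this, the lemma follows from the formula $\nabla_\tau X=-\pr(u\cdot\tau)$.

Join two eigenbundles of $\hat u$ on adjacent segments if their eigenvalues agree at the common endpoint. This arranges the eigenbundles into chains. By the choice of $\xi$, no chain closes up, and along each chain the eigenvalue vanishes at no more than one passage through a marked point. At the other passages, the eigenbundle lies in $\C^{v'}$ and the matching condition is just continuity. So the part of $\cD_{c^0}$ of weight zero for $L$ is a direct sum over the chains. Each summand is the operator $\cD$ of a bow on a line with at most one marked point, whose ranks are zero far away.

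Let $d_\pm$ be the ranks of a chain next to its marked point, and put $d_\pm=0$ if it has none. By (F1), the cokernel of the summand has quaternionic dimension
\[
\frac12(d_++d_-)-\frac12\sum_{\text{edges}}(d'-d'')^2,
\]
where $d',d''$ are the ranks next to an edge. Since $\sum|d'-d''|\geq d_++d_-$, this number is at most zero. This proves the claim.
\end{proof}

\begin{proposition}\label{prop adm}
The vector field $X$ on $M_v$ is admissible.
\end{proposition}
\begin{proof}
We have $|X|\leq\|Y\|$, and $\nabla X$ is bounded by Lemmas \ref{lem quot} and \ref{lem sup}. There are finitely many zeros by (F3). Where $0<|X|<\delta$, Lemma \ref{lem nondeg} gives $\bigl|d|X|\bigr|=|\nabla_XX|/|X|\geq\delta$. By completeness, the downward gradient flow of $|X|$ from such a point reaches a zero within distance one. So the set $\{|X|<\delta\}$ is relatively compact.
\end{proof}

\subsection{The potential on a bow variety}\label{sec bow F}

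\begin{proposition}\label{prop pot}
The manifold $M_v$ has a subcritical potential, with $\kappa=\frac78$.
\end{proposition}
\begin{proof}
Write $\mathbf T=(T_1,T_2,T_3)$ and $f=|\mathbf T|^2$. Nahm's equations give
\begin{equation}\label{eq f}
f'=2\la\mathbf T,\nabla_s\mathbf T\ra=6\la T_1,[T_2,T_3]\ra,\qquad f''=6|\nabla_s\mathbf T|^2.
\end{equation}
The \emph{zone} of a pole $\lambda$ is the sixth of its segment that is closest to $\lambda$. Let $\tilde f=f-|\varrho|^2(s-\lambda)^{-2}$ on each zone, and $\tilde f=f$ elsewhere. Inserting the expansion (F2) in the last equation in \eqref{eq f} shows that the coefficients of $|s-\lambda|^{-1}$ and $|s-\lambda|^{-1/2}$ in $f$ vanish. So $\tilde f$ is bounded. For a large constant $C_0$, set
\[
F=C_0+\frac23\int\tilde f\,ds+\frac12|B|^2.
\]
This function is invariant under the torus. If we omit $\epsilon$-neighbourhoods of the poles from the integral, we get a smooth $\cG$-invariant function on $\cA$. By Lemma \ref{lem quot}, its quaternionic Hessian on $M_v$ is the metric, with the same neighbourhoods omitted from the integral. Letting $\epsilon\downarrow0$ shows that $\Hess_\HH F=1$.

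To estimate $dF$, let $\phi$ be the continuous function that vanishes at the ends of all segments, equals $s-\lambda$ on the zone of $\lambda$, and is affine on the rest of each segment. Outside the zones, $-\frac12\leq\phi'\leq0$. Let $\tau$ be a tangent vector, with components $\boldsymbol\tau$ along $\mathbf T$ and $\tau_B$ along $B$. By \eqref{eq f}, the corresponding variations of $f$ and $f'$ are $2\la\mathbf T,\boldsymbol\tau\ra$ and $6\la\nabla_s\mathbf T,\boldsymbol\tau\ra$. The first of these is bounded. Integrating the derivative of its product with $\phi$ gives $\int\la\phi'\mathbf T+3\phi\nabla_s\mathbf T,\boldsymbol\tau\ra\,ds=0$. So
\begin{equation}\label{eq dF}
dF(\tau)=\frac43\int\la\mathbf R,\boldsymbol\tau\ra\,ds+\la B,\tau_B\ra,\qquad\text{where }\mathbf R=\Bigl(1+\frac{\phi'}2\Bigr)\mathbf T+\frac32\phi\,\nabla_s\mathbf T.
\end{equation}
Using \eqref{eq f} again, we compute that
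\begin{equation}\label{eq R2}
|\mathbf R|^2=\omega f+\Bigl(\frac32\phi f+\frac38\phi^2f'\Bigr)',\qquad\text{where }\omega=1-\frac{\phi'}2+\frac{{\phi'}^2}4.
\end{equation}
We have $\omega=\frac34$ on the zones, and $\omega\leq\frac{21}{16}$ elsewhere. On a zone, the right hand side of \eqref{eq R2} vanishes for $f=(s-\lambda)^{-2}$, so we may replace $f$ by $\tilde f$ there. Integration then gives
\begin{equation}\label{eq intR}
\int|\mathbf R|^2\,ds=\int\omega\tilde f\,ds+\text{const}.
\end{equation}

The integral of $\tilde f$ over each zone is nonnegative. Indeed, let $s$ be the distance to the pole, and $\Theta(s)=\int_0^s\tilde f$. Integrating \eqref{eq R2} gives $\frac38(s^2\Theta)''=\int_0^s|\mathbf R|^2\geq0$. Since $s^2\Theta$ and its derivative vanish at zero, $\Theta\geq0$. Outside the zones, $\tilde f\geq0$. So $F\geq C_0$, and \eqref{eq dF} and \eqref{eq intR} imply that
\[
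|dF|^2\leq\frac{16}9\cdot\frac{21}{16}\int\tilde f\,ds+|B|^2+C\leq\frac72F,
\]
if $C_0$ is large enough.
\end{proof}

This completes the proof of Theorem \ref{thm bow}.

\begin{thebibliography}{99}

\bibitem{AF} L.\ Alvarez-Gaum\'e and D.Z.\ Freedman, {\it Potentials for the supersymmetric nonlinear $\sigma$-model}, Comm.\ Math.\ Phys.\ 91 (1983), 87--101.
\bibitem{AS} M.F.\ Atiyah and G.B.\ Segal, {\it The index of elliptic operators: II}, Ann.\ Math.\ 87 (1968), 531--545.
\bibitem{AS3} M.F.\ Atiyah and I.M.\ Singer, {\it The index of elliptic operators: III}, Ann.\ Math.\ 87 (1968), 546--604.
\bibitem{Bielawski} R.\ Bielawski, {\it Asymptotic metrics for $SU(N)$-monopoles with maximal symmetry breaking}, Comm.\ Math.\ Phys.\ 199 (1998), 297--325.
\bibitem{BD} R.\ Bielawski and A.S.\ Dancer, {\it The geometry and topology of toric hyperk\"ahler manifolds}, Comm.\ Anal.\ Geom.\ 8 (2000), 727--760.
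\bibitem{Braverman} M.\ Braverman, {\it Index theorem for equivariant Dirac operators on non-compact manifolds}, K-Theory 27 (2002), 61--101.
\bibitem{Cherkis} S.A.\ Cherkis, {\it Instantons on gravitons}, Comm.\ Math.\ Phys.\ 306 (2011), 449--483.
\bibitem{Chernoff} P.R.\ Chernoff, {\it Essential self-adjointness of powers of generators of hyperbolic equations}, J.\ Funct.\ Anal.\ 12 (1973), 401--414.
\bibitem{CFKS} H.L.\ Cycon, R.G.\ Froese, W.\ Kirsch and B.\ Simon, {\it Schr\"odinger operators}, Springer (1987).
\bibitem{DE} D.-E.\ Diaconescu and R.\ Entin, {\it A nonrenormalization theorem for the $d=1$, $N=8$ vector multiplet}, Phys.\ Rev.\ D 56 (1997), 8045--8052.
\bibitem{DHSV} R.\ Dijkgraaf, L.\ Hollands, P.\ Su{\l}kowski and C.\ Vafa, {\it Supersymmetric gauge theories, intersecting branes and free fermions}, J.\ High Energy Phys.\ 02 (2008), 106.
\bibitem{DR} P.\ Dimakis and F.\ Rochon, {\it Asymptotic geometry at infinity of quiver varieties}, preprint (2024).
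\bibitem{DF} H.\ Donnelly and C.\ Fefferman, {\it $L^2$-cohomology and index theorem for the Bergman metric}, Ann.\ Math.\ 118 (1983), 593--618.
\bibitem{FKS} K.\ Fritzsch, C.\ Kottke and M.\ Singer, {\it Monopoles and the Sen conjecture: Part I}, arXiv:1811.00601.
\bibitem{Gibbons} G.W.\ Gibbons, {\it The Sen conjecture for fundamental monopoles of distinct type}, Phys.\ Lett.\ B 382 (1996), 53--59, arXiv:hep-th/9603176.
\bibitem{GP} G.\ Grantcharov and Y.S.\ Poon, {\it Geometry of hyper-K\"ahler connections with torsion}, Comm.\ Math.\ Phys.\ 213 (2000), 19--37.
\bibitem{HHM} T.\ Hausel, E.\ Hunsicker and R.\ Mazzeo, {\it Hodge cohomology of gravitational instantons}, Duke Math.\ J.\ 122 (2004), 485--548.
\bibitem{Hitchin} N.J.\ Hitchin, {\it $L^2$-cohomology of hyperk\"ahler quotients}, Comm.\ Math.\ Phys.\ 211 (2000), 153--165.
\bibitem{HKLR} N.J.\ Hitchin, A.\ Karlhede, U.\ Lindstr\"om and M.\ Ro\v{c}ek, {\it Hyperk\"ahler metrics and supersymmetry}, Comm.\ Math.\ Phys.\ 108 (1987), 535--589.
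\bibitem{HW} P.\ Hochs and H.\ Wang, {\it A fixed point theorem on noncompact manifolds}, arXiv:1512.07812.
\bibitem{Hurtubise} J.\ Hurtubise, {\it The classification of monopoles for the classical groups}, Comm.\ Math.\ Phys.\ 120 (1989), 613--641.
\bibitem{KR} C.\ Kottke and F.\ Rochon, {\it $L^2$-cohomology of quasi-fibered boundary metrics}, arXiv:2103.16655.
\bibitem{LWY} K.\ Lee, E.J.\ Weinberg and P.\ Yi, {\it The moduli space of many BPS monopoles for arbitrary gauge groups}, Phys.\ Rev.\ D 54 (1996), 1633--1643.
\bibitem{McNeal} J.D.\ McNeal, {\it $L^2$ harmonic forms on some complete K\"ahler manifolds}, Math.\ Ann.\ 323 (2002), 319--349.
\bibitem{Nakajima} H.\ Nakajima, {\it Towards geometric Satake correspondence for Kac--Moody algebras: Cherkis bow varieties and affine Lie algebras of type $A$}, Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.\ 56 (2023), arXiv:1810.04293.
\bibitem{NT} H.\ Nakajima and Y.\ Takayama, {\it Cherkis bow varieties and Coulomb branches of quiver gauge theories of affine type $A$}, Selecta Math.\ 23 (2017), 2553--2633.
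\bibitem{Sen} A.\ Sen, {\it Dyon--monopole bound states, self-dual harmonic forms on the multi-monopole moduli space, and $SL(2,\Z)$ invariance in string theory}, Phys.\ Lett.\ B 329 (1994), 217--221.
\bibitem{SY} M.\ Stern and P.\ Yi, {\it Counting Yang--Mills dyons with index theorems}, Phys.\ Rev.\ D 62 (2000), 125006.
\bibitem{Takayama} Y.\ Takayama, {\it Nahm's equations, quiver varieties and parabolic sheaves}, Publ.\ Res.\ Inst.\ Math.\ Sci.\ 52 (2016), 1--41.
\bibitem{VW} C.\ Vafa and E.\ Witten, {\it A strong coupling test of S-duality}, Nuclear Phys.\ B 431 (1994), 3--77.
\bibitem{Verbitsky} M.\ Verbitsky, {\it Action of the Lie algebra of $SO(5)$ on the cohomology of a hyper-K\"ahler manifold}, Funct.\ Anal.\ Appl.\ 24 (1990), 229--230.
\bibitem{Witten82} E.\ Witten, {\it Supersymmetry and Morse theory}, J.\ Differential Geom.\ 17 (1982), 661--692.
\bibitem{Witten09} E.\ Witten, {\it Geometric Langlands from six dimensions}, arXiv:0905.2720.

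\end{thebibliography}
\end{document}
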